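\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{pro}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{oss}[teo]{Remark}

\begin{document}

\title{A Franchetta theorem for strata and orbit closures\\ of abelian differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, over any connected component of a stratum of holomorphic abelian differentials of genus $g\geqslant2$, the Picard group of the generic curve is freely generated by the zeros of the differential. More generally, we compute the Mordell--Weil rank of the tautological factor of the Jacobian over any finite unramified cover of any $\mathrm{GL}_2^+(\R)$-orbit closure. For Teichm\"uller curves this is the finiteness theorem of M\"oller. We also determine the first cohomology, with coefficients in the homology of the curve, of all finite unramified covers of strata.
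\end{abstract}

\section*{Introduction}
Franchetta's problem asks for the line bundles that can be chosen rationally on the fibres of a family of curves. Over $\mathcal M_g$, $g\geqslant3$, they are the powers of the canonical bundle, by the work of Harer, Arbarello--Cornalba and Mestrano \cite{harer,ac,mes}. Hain \cite{hain} extended this, up to torsion, to curves with level structure. A section of the family of Jacobians is a normal function, so it has a class in the first cohomology of the base with coefficients in the homology of the curve. Hain computed this group from Johnson's results on the Torelli group.

The same problem can be posed for a stratum of abelian differentials and, more generally, for the closure $\mathcal M$ of a $\mathrm{GL}_2^+(\R)$-orbit in a stratum. Here the topological method is not available. The image of the fundamental group of a stratum in the mapping class group is known in most cases \cite{cs}, but the group itself is not. The infinitesimal invariant of Griffiths, Green and Voisin \cite{grif,green,voi} gives another approach; see \cite{fp} for a recent application to sections of the Picard bundle. However, it depends only on the germ of the section, and over a general orbit closure a local argument cannot suffice.

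The Jacobians over $\mathcal M$ have a distinguished factor $\mathcal A$, with real multiplication by a number field $k$. For a stratum, $\mathcal A$ is the whole Jacobian and $k=\Q$. M\"oller \cite{mol} proved that over a Teichm\"uller curve, and over its finite unramified covers, the Mordell--Weil group of $\mathcal A$ is finite. For arbitrary $\mathcal M$, Filip \cite{fil2} found torsion relations among the sections of $\mathcal A$ defined by the zeros of the differential. Apisa \cite{api} classified the holomorphic sections of the universal curve over strata. As far as we know, it has remained open whether $\mathcal A$ has sections other than those coming from the zeros.

We show that, up to torsion, it has none. Over every finite unramified cover of $\mathcal M$ the rational Mordell--Weil group of $\mathcal A$ is spanned over $k$ by the differences of the zeros, and its rank is
\[
[k:\Q]\cdot\operatorname{rel}(\mathcal M),
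\]
where $\operatorname{rel}(\mathcal M)$ is the dimension of the isoperiodic leaves of $\mathcal M$ (Theorem \ref{mw}). For a component of a stratum we obtain the exact statement: the Picard group of the generic curve is the free abelian group on the zeros (Theorem \ref{pic}). We then go in the direction opposite to Hain's, and deduce that $\dim H^1(\Gamma,H_1(C,\Q))=n-1$ for every subgroup $\Gamma$ of finite index in the fundamental group of a component of a projectivized stratum with $n$ labelled zeros (Theorem \ref{coh}).

The proof evaluates Griffiths' expression for the infinitesimal invariant on the differential and on its Teichm\"uller deformation, using the real lifting of the normal function. The resulting function satisfies an elliptic equation along Teichm\"uller discs. We prove that it is integrable, and that the equation has no nonzero integrable solution. The equation is a pointwise form of the maximal Higgs property used in \cite{mol}. The idea of replacing Hodge theory on the base by harmonic analysis along the orbits is due to Filip \cite{fil1,fil2}.

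Section \ref{one} fixes the notation and states the known results that we use. Section \ref{two} contains the proofs.

\section{Normal functions over orbit closures}\label{one}
Fix $g\geqslant2$ and integers $m_1,\dots,m_n\geqslant0$ with sum $2g-2$. The stratum $\mathcal H(m_1,\dots,m_n)$ parametrizes curves $C$ with distinct labelled points $p_1,\dots,p_n$ and a holomorphic form $\omega$ with divisor $\sum m_ip_i$. We call all the $p_i$ zeros, even when $m_i=0$, and put $Z=\{p_1,\dots,p_n\}$. The class $z=[\omega]\in H^1(C,Z;\CC)$ gives local coordinates on the stratum, called period coordinates. The group $\mathrm{GL}_2^+(\R)$ acts on the stratum through its linear action on $(\re\omega,\im\omega)$. We write $\rho:H^1(C,Z)\to H^1(C)$ for the natural map.

\begin{teo}\textup{\cite{em,emm,wri,fil1,fil2}}\label{str}
Every orbit closure is an algebraic subvariety of the stratum. Its normalization $\mathcal M$ is a smooth orbifold with the following properties.
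\begin{enumerate}
\item Period coordinates identify $\mathcal M$ locally with an open subset of $T_\CC$, where $T\subset H^1(C,Z;\R)$ is a flat subbundle. The field of definition $k\subset\R$ of $T$ is a totally real number field.
\item The locus of forms of area one carries a finite ergodic $\mathrm{SL}_2(\R)$-invariant measure in the Lebesgue class.
\item The family of Jacobians has a quotient $\mathcal A$ such that $H^1(\mathcal A,\R)$ is the direct sum of the $[k:\Q]$ Galois conjugates of $V=\rho(T)$. The field $k$ acts on $\mathcal A$ up to isogeny, and acts on $V$ by scalar multiplication.
\end{enumerate}
\end{teo}

In particular $\omega$ is pulled back from $\mathcal A$. We set $R=T\cap\ker\rho$ and $\operatorname{rel}(\mathcal M)=\dim R$. The local system $R$ is constant, because the zeros are labelled. A connected component of a stratum is an orbit closure, with $T=H^1(C,Z;\R)$, $k=\Q$ and $\operatorname{rel}=n-1$.

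By a \emph{cover of $\mathcal M$} we mean a connected variety $S$ with a finite \'etale map to the orbifold $\mathcal M/\CC^*$. It is smooth and quasi-projective, and it carries a family $\pi:\mathcal C\to S$ with sections $p_i$. The moduli map $S\to\mathcal M_{g,n}$ is finite, since the projectivized stratum is closed in $\mathcal M_{g,n}$. Let $\eta\subset\pi_*\omega_\pi$ be the line bundle with fibre $\CC\omega$, with the metric for which $\|\omega\|^2$ is the area. Let $B$ be the complement of the zero section in $\eta$. It is a finite \'etale cover of $\mathcal M$. We denote by $B_1\subset B$ the locus of area one, and by $\mu$ the lift to $B_1$ of the invariant measure.

For $x=(C,\omega)\in B$ let $\sys(x)$ be the length of the shortest saddle connection.

\begin{teo}\textup{\cite{vee,ema}}\label{sys}
The function $1/\sys$ is integrable with respect to $\mu$.
\end{teo}

Let $\nu\in\mathcal A(S)$ be an algebraic section. By Weil's extension theorem, it is the same to give a rational section. Locally $\nu$ has a \emph{real lifting} $\beta$, which is a real analytic section of the flat bundle $H_1(\mathcal A,\R)$, unique up to $H_1(\mathcal A,\Z)$. The monodromy of $\beta$ is a cocycle, whose class $[\nu]\in H^1(S,H_1(\mathcal A,\Q))$ is the class of the normal function. The next statement is a standard case of the theorem of the fixed part \cite{sz}, applied to the extension of $\Q$ by $H_1(\mathcal A,\Q)$ defined by $\nu$.

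\begin{teo}\label{fix}
If $H_1(\mathcal A,\Q)$ has no nonzero monodromy invariant and $[\nu]=0$, then $\nu$ is torsion.
\end{teo}

Let $\mathcal L$ be the pull-back of the Poincar\'e bundle by $(\nu,\lambda\circ\nu)$, where $\lambda$ is a multiple of the polarization induced on $\mathcal A$ by the Jacobian. We give $\mathcal L$ its canonical (biextension) metric. Its curvature is the Betti form of $\nu$: there is a constant $c>0$ such that
\begin{equation}\label{betti}
c_1(\mathcal L)(v,iv)=c\,\|\nabla_v\beta\|^2
\end{equation}
for every real tangent vector $v$. Here $\nabla$ is the Gauss--Manin connection and the norm is the Hodge norm.

\begin{teo}\textup{\cite[Theorem 1.1]{bhj}, \cite{sch}}\label{growth}
Let $\overline S$ be a smooth compactification of $S$ with normal crossing boundary and unipotent local monodromies. Extend $\mathcal L$ and $\eta$ to algebraic line bundles on $\overline S$. Near a point where the boundary is $t_1\cdots t_r=0$, a local generator $\sigma$ of either bundle satisfies
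\[
\bigl|\log\|\sigma\|\bigr|=O\Bigl(1+\sum_j\bigl|\log|t_j|\bigr|\Bigr).
\]
\end{teo}

\section{The Franchetta theorem}\label{two}
Let $S$ be a cover of $\mathcal M$ and let $\nu\in\mathcal A(S)$. We consider the abelian integral
\[
u=\int_0^{\nu}\omega=\beta(\omega).
\]
It is a holomorphic function on $B$, defined locally and up to periods of $\omega$, and it is homogeneous of degree one. If $\nu$ is the image of $p_i-p_j$, then $u$ is a relative period. We shall prove that $u$ is always a real linear combination of relative periods.

\subsection{The function $\delta\nu$}
At a point $x\in B$ with period coordinate $z$, the vector $\xi=\im z$ lies in $T$, so it is tangent to $B$. It is the Teichm\"uller deformation defined by $\omega$. We put
\begin{equation}\label{def}
\delta\nu(x)=(\nabla_\xi\beta)(\omega)=du(\im z)-\im u .
\end{equation}
The second equality holds because $\nabla_\xi\omega=\im\omega$ and $\beta$ is real. The first expression is the one used by Griffiths \cite{grif} for tensors $\xi\otimes\omega$ with $\xi\cdot\omega=0$. Our tensor does not satisfy this condition, so the choice of the real lifting matters. Since $\beta$ is unique up to flat sections, $\delta\nu$ is a well defined real analytic function on $B$. It is homogeneous of degree one under $\R_{>0}$.

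For $\tau=s+iy$ in the upper half plane $\mathbb H$, let $x_\tau\in B$ be the point defined by the form
\[
\omega_\tau=\re\omega+\tau\im\omega,
\]
so that $x_i=x$. The map $\tau\mapsto x_\tau$ is holomorphic. We put $g_\tau x=y^{-1/2}x_\tau$. The $g_\tau$ form the identity component of the upper triangular subgroup of $\mathrm{SL}_2(\R)$. This group is simply connected, so its action does lift to $B$. It preserves $B_1$ and $\mu$.

Write $u(\tau)=u(x_\tau)$ and define
\[
\phi_x(\tau)=u'(\tau)-\frac{\im u(\tau)}{y}=(\nabla_{\partial/\partial s}\beta)(\omega_\tau).
\]
Since $\im\omega_\tau=y\im\omega$, we have $\delta\nu(x_\tau)=y\,\phi_x(\tau)$. Therefore
\begin{equation}\label{equiv}
\delta\nu(g_\tau x)=y^{1/2}\phi_x(\tau).
\end{equation}

\begin{lem}\label{pde}
The function $\phi=\phi_x$ satisfies
\[
\frac{\partial\phi}{\partial\bar\tau}=\frac{\bar\phi}{2iy},
\qquad
y^2\Bigl(\frac{\partial^2}{\partial s^2}+\frac{\partial^2}{\partial y^2}\Bigr)\re\phi=2\re\phi .
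\]
\end{lem}
\begin{proof}
We have $\phi=u'-(u-\bar u)/(\tau-\bar\tau)$ with $u$ holomorphic. Hence
\[
\phi_{\bar\tau}=\frac{\overline{u'}}{\tau-\bar\tau}-\frac{u-\bar u}{(\tau-\bar\tau)^2}=\frac{\bar\phi}{\tau-\bar\tau}.
\]
The conjugate equation is $(\bar\phi)_\tau=-\phi/(\tau-\bar\tau)$. Differentiating once more gives
\[
\phi_{\tau\bar\tau}=-\frac{\phi+\bar\phi}{(\tau-\bar\tau)^2}=\frac{\re\phi}{2y^2},
\]
and we take real parts.
\end{proof}

\subsection{The integrability of $\delta\nu$}
This is the step in which we use that $\nu$ is algebraic.

\begin{pro}\label{int}
The function $\delta\nu$ is integrable on $B_1$.
\end{pro}
\begin{proof}
We may replace $S$ by a finite \'etale cover. Adding a level three structure, we can assume that Theorem \ref{growth} applies. We choose $\overline S$ so that the moduli map extends to $\overline S\to\overline M_{g,n}$. Below, $K$ denotes positive constants independent of $x$.

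\medskip\noindent\textit{Step 1. The bundle $\eta$ is ample on $S$.}
We have
\[
\omega_\pi\Bigl(\sum p_i\Bigr)\cong\pi^*\eta\otimes\mathcal O_{\mathcal C}\Bigl(\sum(m_i+1)p_i\Bigr),
\]
and the left hand side is trivial along each $p_i$. Hence the class $\kappa_1=\pi_*\bigl(c_1(\omega_\pi(\sum p_i))^2\bigr)$ equals $(2g-2+n)\,\eta$ in $\Pic(S)\otimes\Q$. Now $\kappa_1$ is ample on $\overline M_{g,n}$ \cite{cor} and $S\to M_{g,n}$ is finite.

\medskip
We can therefore choose $N>0$ and finitely many algebraic sections $\sigma_j$ that generate $\mathcal L^{-1}\otimes\eta^N$ on $S$. The function $\psi=\log\sum\|\sigma_j\|^2$ is smooth on $S$ and satisfies
\begin{equation}\label{ddc}
c_1(\mathcal L)\leqslant dd^c\psi+N\,c_1(\eta).
\end{equation}

\noindent\textit{Step 2. On $B_1$ we have $|\psi|\leqslant K(1+\sys^{-2})$.}
The $\sigma_j$ are meromorphic on $\overline S$ and have no common zero on $S$. By Theorem \ref{growth} and the \L ojasiewicz inequality, $|\psi|\leqslant K(1+|\log d|)$, where $d$ is the distance to $\overline S\setminus S$. Since $S\to M_{g,n}$ is proper, the boundary of $\overline S$ maps into the boundary of $\overline M_{g,n}$. Near a boundary point of $\overline S$ we thus get
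\[
|\psi|\leqslant K\Bigl(1+\max_e\bigl|\log|t_e|\bigr|\Bigr),
\]
where the $t_e$ are the smoothing parameters of the nodes of the limit stable curve.

For each node, $C\setminus Z$ contains an annulus of modulus at least $\frac1{2\pi}|\log|t_e||-K$. By stability its core is neither trivial nor peripheral in $C\setminus Z$. The infimum of the flat lengths in such a homotopy class is realized by a nonempty chain of saddle connections, so it is at least $\sys(x)$. Since the area is one, the length--area inequality bounds the modulus by $\sys(x)^{-2}$. The assertion follows from the compactness of $\overline S$.

\medskip\noindent\textit{Step 3. Conclusion.}
Fix discs $D\Subset D'\Subset\mathbb H$ and a smooth function $\chi\geqslant0$ with compact support in $D'$, equal to $1$ on $D$. For $x\in B_1$, pull back (\ref{ddc}) by $\tau\mapsto x_\tau$. We have $\|\omega_\tau\|^2=y$, so $c_1(\eta)$ pulls back to $-dd^c\log y$, which does not depend on $x$. For $\tau\in D'$ we have $\sys(g_\tau x)\geqslant\sys(x)/K$. As $c_1(\mathcal L)\geqslant0$, Step 2 gives
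\[
\int_Dc_1(\mathcal L)\leqslant\int_{D'}\psi\,dd^c\chi+K\leqslant K\bigl(1+\sys(x)^{-2}\bigr).
\]
By the Cauchy--Schwarz inequality $|\phi_x|^2\leqslant y\,\|\nabla_{\partial/\partial s}\beta\|^2$. With (\ref{betti}) we obtain
\[
\int_D|\phi_x|\,ds\,dy\leqslant K\Bigl(\int_D|\phi_x|^2ds\,dy\Bigr)^{1/2}\leqslant K\bigl(1+\sys(x)^{-1}\bigr).
\]
Finally, the invariance of $\mu$, formula (\ref{equiv}) and Tonelli's theorem give
\[
\operatorname{area}(D)\int_{B_1}|\delta\nu|\,d\mu=\int_{B_1}\int_Dy^{1/2}|\phi_x|\,ds\,dy\,d\mu(x).
\]
The right hand side is finite by Theorem \ref{sys}.
\end{proof}

\subsection{The vanishing of $\delta\nu$}

\begin{teo}\label{lin}
We have $\delta\nu=0$. Locally on $B$, $u=\ell(z)$ for a flat real linear form $\ell$ on $T$.
\end{teo}
\begin{proof}
Denote by $\oint$ the average over the hyperbolic circle of radius $1$ centred at $i\in\mathbb H$. An eigenfunction $h$ of the hyperbolic Laplacian $y^2(\partial_s^2+\partial_y^2)$ with eigenvalue $2$ satisfies $\oint h=a\,h(i)$, where $a=\cosh1>1$. This applies to $h=y^{-1}$ and, by Lemma \ref{pde}, to $h=\re\phi_x$. Put $f=\re\delta\nu$. By (\ref{equiv}),
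\[
a\,f(x)=\oint y^{-1/2}f(g_\tau x).
\]
Taking norms in $L^1(\mu)$ we find
\[
a\|f\|_1\leqslant\Bigl(\oint y^{-1/2}\Bigr)\|f\|_1\leqslant\Bigl(\oint y^{-1}\Bigr)^{1/2}\|f\|_1=\sqrt a\,\|f\|_1 .
\]
Since $\|f\|_1$ is finite by Proposition \ref{int}, it is zero. The function $f$ is continuous and $\mu$ has full support, so $f=0$ on $B_1$.

Hence $\phi_x=ih$ with $h$ real. The first equation of Lemma \ref{pde} becomes $h_s=0$, $h_y=h/y$, so that $\phi_x(\tau)=y\,\phi_x(i)$. Then $\delta\nu(g_\tau x)=y^{3/2}\delta\nu(x)$. Since $g_\tau$ preserves the $L^1$ norm, $\delta\nu$ vanishes on $B_1$, and by homogeneity on $B$.

Choose real linear coordinates on $T$, and let $z_j$ be the corresponding period coordinates. By (\ref{def}) we have proved that
\[
\sum_j\frac{\partial u}{\partial z_j}\,(z_j-\bar z_j)=u-\bar u .
\]
Applying $\partial/\partial\bar z_j$ shows that the holomorphic function $\partial u/\partial z_j$ is real, hence constant. As $u$ is homogeneous of degree one, it is a linear form with real coefficients.
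\end{proof}

The last step is a version of Kontsevich's observation that complex manifolds invariant under $\mathrm{GL}_2^+(\R)$ are linear (see \cite{mol2}).

\begin{lem}\label{noinv}
The local system $T^*$ has no nonzero flat section on $S$.
\end{lem}
\begin{proof}
A flat section $\ell$ defines a function $\ell(\im z)$ on $B_1$, which is multiplied by $y^{1/2}$ under $g_{iy}$. Since $\mu$ is finite and invariant, this function vanishes. Hence $\ell=0$.
\end{proof}

\begin{teo}\label{mw}
Let $S$ be a cover of an orbit closure $\mathcal M$. Then $\mathcal A(S)\otimes\Q$ is a $k$-vector space of dimension $\operatorname{rel}(\mathcal M)$, spanned by the images of the divisors $p_i-p_j$. In particular $\mathcal A(S)$ has rank $[k:\Q]\operatorname{rel}(\mathcal M)$.
\end{teo}
\begin{proof}
We denote by a subscript $k$ the spaces of vectors defined over $k$. Let $\nu\in\mathcal A(S)$, choose a real lifting near a base point, and let $c:\pi_1(S)\to H_1(\mathcal A,\Z)$ be its monodromy cocycle. Let $\ell$ be the form given by Theorem \ref{lin}. Analytic continuation of the identity $\beta(\omega)=\ell(z)$ gives
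\begin{equation}\label{cocycle}
\gamma\ell-\ell=c(\gamma)\circ\rho\quad\text{on }T,\qquad\gamma\in\pi_1(S).
\end{equation}
This is a linear system in $\ell$ with coefficients in $k$. By Lemma \ref{noinv} its solution is unique, so $\ell\in T_k^*$. The restriction $\ell|_R$ does not depend on the lifting. We get a map
\[
r:\mathcal A(S)\otimes\Q\longrightarrow R_k^*,\qquad r(\nu)=\ell|_R ,
\]
which is $k$-linear because $k$ acts on $\omega$ by scalar multiplication.

For the image of $p_i-p_j$, the form $\ell$ is evaluation on a path from $p_j$ to $p_i$. The restrictions of these forms span $R_k^*$. It remains to show that $r$ is injective.

Suppose that $\ell|_R=0$. Then $\ell$ descends to $V_k^*$, and (\ref{cocycle}) says that the image of $c$ in $V_k^*$ is a coboundary. The restriction map $H_1(\mathcal A,\Q)\to V_k^*$ is injective, since a rational class that annihilates $V$ annihilates all its conjugates. Both spaces have the same dimension over $\Q$, so it is an isomorphism. Thus $[\nu]=0$. Moreover $V^*\subset T^*$ has no invariants, by Lemma \ref{noinv}. By Theorem \ref{fix}, $\nu$ is torsion.
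\end{proof}

\begin{oss}
The group $\mathcal A(S)$ is finitely generated by the Lang--N\'eron theorem. So it is finite exactly when $\operatorname{rel}(\mathcal M)=0$. For Teichm\"uller curves this is M\"oller's theorem \cite{mol}. The injectivity of $r$ on the span of the zeros is Filip's torsion theorem \cite{fil2}.
\end{oss}

\begin{oss}
The canonical double covers of the points of a component of a stratum of quadratic differentials, which are not squares and have at most simple poles, form an orbit closure. Here we mark all the preimages of the singularities. Then $T$ is the anti-invariant part of the relative cohomology, and $\mathcal A$ is isogenous to the Prym variety. Its rank over every cover is therefore the number of singularities of even order.
\end{oss}

\subsection{The case of strata}
From now on $\mathcal M=\mathcal H$ is a connected component of a stratum, so that $\mathcal A$ is the family of Jacobians. An automorphism of the generic point of $\mathcal H$ acts trivially on $H^1(C,Z)$, and is therefore trivial. Hence the generic curve $C_{\mathcal H}$ is defined over the function field of $\mathcal H$.

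\begin{teo}\label{pic}
We have $\Pic(C_{\mathcal H})=\Z p_1\oplus\dots\oplus\Z p_n$. For every cover $S$ of $\mathcal H$, the classes of $p_1,\dots,p_n$ form a basis of $(\Pic\mathcal C/\pi^*\Pic S)\otimes\Q$.
\end{teo}
\begin{proof}
The second statement follows from Theorem \ref{mw}, and it shows that the $p_i$ are independent. For the first, it suffices to consider a class $\nu$ of degree zero. It extends to a section of the Jacobians over $\mathcal H$. This section is constant on the $\CC^*$-orbits, because every morphism from $\CC^*$ to an abelian variety is constant. So Theorem \ref{lin} applies, after adding a level structure. Locally
\[
u=\int_\ell\omega\qquad\text{with }\ell\in H_1(C,Z;\R),
\]
and $\gamma\ell-\ell\in H_1(C,\Z)$ for every loop $\gamma$ in $\mathcal H$.

We claim that $\ell$ is integral. Let $e$ be the core curve of a flat cylinder of $(C,\omega)$. A full shear of the cylinder is a loop in $\mathcal H$ whose monodromy is the Dehn twist along $e$. Hence $(\ell\cdot e)[e]\in H_1(C,\Z)$. The curve $e$ is simple and has nonzero period, so $[e]$ is primitive. Thus $\ell\cdot e\in\Z$.

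By \cite{zor} we can choose the base point $(C,\omega)\in\mathcal H$ so that it consists of a single horizontal cylinder. We place the zeros of order $0$ on its boundary. Each horizontal saddle connection appears once on the top and once on the bottom of the cylinder. The segment joining the two midpoints is the core of another cylinder. It crosses that saddle connection once and crosses no other. These curves, together with the horizontal core, generate $H_1(C\setminus Z,\Z)$, which is the dual of $H_1(C,Z;\Z)$. This proves the claim.

Subtracting the divisor $\partial\ell$ from $\nu$, we may assume that $u=0$. Then $\nu$ is torsion by the injectivity of $r$, so $\beta$ is flat. Since $\beta(\omega)=0$ and the classes $[\omega]$ fill an open subset of $H^1(C,\CC)$, we get $\beta=0$.
\end{proof}

To pass from line bundles to cohomology we need a local computation. Put $F=H^0(C,\omega_C)$. For $v\in H^1(C,Z;\CC)$ let $\xi_v\in H^1(C,T_C)$ be its Kodaira--Spencer class. The condition $\rho(v)\in F$ means that $\xi_v\cdot\omega=0$. In that case $\xi_v$ is a combination of Schiffer variations, possibly of higher order, supported on the zeros of $\omega$.

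\begin{lem}\label{schiffer}
Let $\zeta\in F$ be such that $\xi_v\cdot\zeta=0$ for all $v\in\rho^{-1}(F)$. Then $\zeta\in\CC\omega$.
\end{lem}
\begin{proof}
Represent $v$ by a closed form $\sigma$ vanishing near $Z$. The deformation $\omega+t\sigma$ has Beltrami differential $\sigma^{0,1}/\omega$. So, up to a universal constant,
\[
\langle\xi_v\cdot\zeta,\zeta'\rangle=\int_C\frac{\zeta\zeta'}{\omega}\wedge\sigma,\qquad\zeta'\in F.
\]
The annihilator of $\rho^{-1}(F)$ in $H^1(C\setminus Z,\CC)$ is $F$. Hence for every $\zeta'\in F$ there is a meromorphic function $f$, unique up to constants, such that $\zeta\zeta'/\omega-df$ is holomorphic.

Suppose that $\zeta/\omega$ is not constant, and let $P$ be its polar divisor. The assignment $\zeta'\mapsto f$ is a linear map $F\to H^0(P-P_{\mathrm{red}})/\CC$ with kernel $H^0(\omega_C(-P))$. The function $\zeta/\omega$ belongs to $H^0(P)$ and not to $H^0(P-P_{\mathrm{red}})$. By Riemann--Roch,
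\[
\deg P+1-h^0(P)=g-h^0(\omega_C(-P))\leqslant h^0(P)-2 .
\]
Thus $2h^0(P)\geqslant\deg P+3$. Since $0\leqslant P\leqslant\operatorname{div}\omega$, this contradicts Clifford's theorem.
\end{proof}

\begin{lem}\label{forms}
Let $S$ be a cover of $\mathcal H$. Every closed holomorphic $2$-form on $\mathcal C$ is pulled back from $S$.
\end{lem}
\begin{proof}
Modulo $\pi^*\Omega^2_S$, such a form is a $1$-form $\alpha$ on $S$ with values in $F$, and $\nabla\alpha=0$. We must show that $\alpha=0$. We pull it back to $B$, where $\nabla\omega=\rho$.

The cup product $(\alpha,\omega)$ vanishes because $F$ is isotropic. Differentiating, we get
\[
(\alpha(v),\rho(w))=(\alpha(w),\rho(v))
\]
for all tangent vectors $v,w$. If $\rho(v)\in F$, the right hand side vanishes for every $w$, so $\alpha(v)=0$. The equation $\nabla\alpha=0$, taken modulo $F$, reads $\xi_v\cdot\alpha(w)=\xi_w\cdot\alpha(v)$. Hence $\xi_v\cdot\alpha(w)=0$ for all $v\in\rho^{-1}(F)$. By Lemma \ref{schiffer}, $\alpha=\vartheta\otimes\omega$ for a $1$-form $\vartheta$.

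Now $0=\nabla\alpha=d\vartheta\otimes\omega-\vartheta\wedge\rho$. Modulo $\CC\omega$ the map $\rho$ has rank $2g-1\geqslant2$, and this forces $\vartheta=0$.
\end{proof}

\begin{teo}\label{coh}
For every cover $S$ of $\mathcal H$ we have
\[
H^2(\mathcal C,\Q)=\pi^*H^2(S,\Q)\oplus\Q[p_1]\oplus\dots\oplus\Q[p_n].
\]
For every subgroup $\Gamma$ of finite index in the orbifold fundamental group of $\mathcal H/\CC^*$, the classes of $p_2-p_1,\dots,p_n-p_1$ form a basis of $H^1(\Gamma,H_1(C,\Q))$.
\end{teo}
\begin{proof}
We use the mixed Hodge theory of \cite{del}. The quotient $E=H^2(\mathcal C,\Q)/\pi^*H^2(S,\Q)$ has weights at least $2$. The classes in $F^2H^2(\mathcal C,\CC)$ are represented by closed holomorphic $2$-forms, so $F^2E_\CC=0$ by Lemma \ref{forms}. Therefore $E$ is pure of type $(1,1)$. It is then a quotient of the polarizable Hodge structure $H^2(\overline{\mathcal C},\Q)$, where $\overline{\mathcal C}$ is a smooth projective compactification. By semisimplicity and the Lefschetz $(1,1)$ theorem, $E$ is spanned by divisor classes. By Theorem \ref{pic} it is spanned by the $[p_i]$.

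The Leray spectral sequence of $\pi$ degenerates, so
\[
\dim H^1(S,H_1(C,\Q))=\dim E-1\leqslant n-1 .
\]
On the other hand, consider the exact sequence of local systems
\[
0\to H_1(C,\Q)\to H_1(C,Z;\Q)\to\widetilde H_0(Z,\Q)\to0 .
\]
Its connecting map sends a divisor of degree zero supported on $Z$ to its class. This map is injective by Lemma \ref{noinv}. Hence equality holds, and both statements follow for $\Gamma=\pi_1(S)$.

A general $\Gamma$ contains some $\pi_1(S)$ with finite index. Restriction to this subgroup is injective in rational cohomology, and the $n-1$ classes are defined on $\Gamma$.
\end{proof}

\begin{cor}
Let $g\geqslant2$, and let $\Gamma$ be a subgroup of finite index in the pure mapping class group of a surface of genus $g$ with $m\geqslant0$ marked points. Then $\dim H^1(\Gamma,H_1(C,\Q))=m$.
\end{cor}
\begin{proof}
Let $M\to\mathcal M_{g,m}$ be the cover defined by $\Gamma$, and call $q_1,\dots,q_m$ the marked points. Pull it back to the projectivized stratum with $2g-2$ simple zeros and $m$ zeros of order $0$, and take a connected component $M'$. Since $M'\to M$ is dominant, the image of its fundamental group has finite index. By Theorem \ref{coh}, $H^1(\Gamma,H_1(C,\Q))$ then injects into the space of rational divisors of degree zero supported on $Z$.

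The image is invariant under the relabellings of the simple zeros that preserve $M'$. These act transitively, because on a fixed curve the pairs formed by a canonical divisor and one of its points form an irreducible variety. So the image lies in the span of the $m$ independent divisors $\operatorname{div}\omega-(2g-2)q_j$. Their classes are defined on $M$.
\end{proof}

\begin{oss}
The covers must be unramified. Griffiths' normal function in genus four \cite{grif}, the difference of the two trigonal pencils, has infinite order and is defined on a ramified double cover of $\mathcal M_4$. Note also that the argument sees a section only through the integral of $\omega$. For a general orbit closure it gives no information on the factor of the Jacobian complementary to $\mathcal A$.
\end{oss}

\begin{thebibliography}{99}
\bibitem{api} P. Apisa, \emph{$\mathrm{GL}_2\R$-invariant measures in marked strata: generic marked points, Earle--Kra for strata and illumination}, Geom. Topol. 24 (2020).
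\bibitem{ac} E. Arbarello, M. Cornalba, \emph{The Picard groups of the moduli spaces of curves}, Topology 26 (1987).
\bibitem{bhj} J. I. Burgos Gil, D. Holmes, R. de Jong, \emph{Singularities of the biextension metric for families of abelian varieties}, Forum Math. Sigma 6 (2018).
\bibitem{cs} A. Calderon, N. Salter, \emph{Framed mapping class groups and the monodromy of strata of abelian differentials}, J. Eur. Math. Soc. 25 (2023).
\bibitem{cor} M. Cornalba, \emph{On the projectivity of the moduli spaces of curves}, J. Reine Angew. Math. 443 (1993).
\bibitem{del} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).
\bibitem{ema} A. Eskin, H. Masur, \emph{Asymptotic formulas on flat surfaces}, Ergodic Theory Dynam. Systems 21 (2001).
\bibitem{em} A. Eskin, M. Mirzakhani, \emph{Invariant and stationary measures for the $\mathrm{SL}(2,\R)$ action on moduli space}, Publ. Math. IH\'ES 127 (2018).
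\bibitem{emm} A. Eskin, M. Mirzakhani, A. Mohammadi, \emph{Isolation, equidistribution, and orbit closures for the $\mathrm{SL}(2,\R)$ action on moduli space}, Ann. of Math. 182 (2015).
\bibitem{fp} L. Fassina, G. P. Pirola, \emph{A few remarks on sections of the Picard bundle of family of curves}, arXiv:2602.14888.
\bibitem{fil1} S. Filip, \emph{Semisimplicity and rigidity of the Kontsevich--Zorich cocycle}, Invent. Math. 205 (2016).
\bibitem{fil2} S. Filip, \emph{Splitting mixed Hodge structures over affine invariant manifolds}, Ann. of Math. 183 (2016).
\bibitem{green} M. Green, \emph{Griffiths' infinitesimal invariant and the Abel--Jacobi map}, J. Differential Geom. 29 (1989).
\bibitem{grif} P. Griffiths, \emph{Infinitesimal variations of Hodge structure III}, Compositio Math. 50 (1983).
\bibitem{hain} R. Hain, \emph{Torelli groups and geometry of moduli spaces of curves}, in Current topics in complex algebraic geometry, MSRI Publ. 28 (1995).
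\bibitem{harer} J. Harer, \emph{The second homology group of the mapping class group of an orientable surface}, Invent. Math. 72 (1983).
\bibitem{mes} N. Mestrano, \emph{Conjecture de Franchetta forte}, Invent. Math. 87 (1987).
\bibitem{mol} M. M\"oller, \emph{Periodic points on Veech surfaces and the Mordell--Weil group over a Teichm\"uller curve}, Invent. Math. 165 (2006).
\bibitem{mol2} M. M\"oller, \emph{Linear manifolds in the moduli space of one-forms}, Duke Math. J. 144 (2008).
\bibitem{sch} W. Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973).
\bibitem{sz} J. Steenbrink, S. Zucker, \emph{Variation of mixed Hodge structure I}, Invent. Math. 80 (1985).
\bibitem{vee} W. Veech, \emph{Siegel measures}, Ann. of Math. 148 (1998).
\bibitem{voi} C. Voisin, \emph{Une remarque sur l'invariant infinit\'esimal des fonctions normales}, C. R. Acad. Sci. Paris 307 (1988).
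\bibitem{wri} A. Wright, \emph{The field of definition of affine invariant submanifolds of the moduli space of abelian differentials}, Geom. Topol. 18 (2014).
\bibitem{zor} A. Zorich, \emph{Explicit Jenkins--Strebel representatives of all strata of abelian and quadratic differentials}, J. Mod. Dyn. 2 (2008).
\end{thebibliography}

\end{document}
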